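\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,enumitem}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}\newcommand{\SL}{\mathrm{SL}}\newcommand{\wt}{\mathrm{wt}}
\newcommand{\g}{\mathfrak g}\newcommand{\sh}{\mathsf s}\newcommand{\Hi}{\mathsf H}
\newcommand{\Od}{\mathsf O}\newcommand{\cZ}{\mathcal Z}\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\rm(\arabic*)}

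\begin{document}
\title{The dimension formula for MacMahon-like $q$-series of level two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M32, 11F11, 11F67, 17B01}
\keywords{Divisor sums, Ihara bracket, partitions, $q$-multiple zeta values, quantum modular forms}

\begin{abstract}
MacMahon-like $q$-series with signs and parity conditions span the algebra of $q$-multiple zeta values of level two. We determine the dimension of this algebra in every weight: its Hilbert series is $1/(1-3X-X^2+3X^3+2X^4)$. This is the formula conjectured by Bachmann and K\"uhn, with $\SL_2(\Z)$ replaced by $\Gamma(2)$, and it is an unconditional $q$-analogue of Deligne's theorem on Euler sums. We also show that the algebra is a polynomial ring over the ring of modular forms, and we count the generators and relations of the Lie algebra which governs it.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

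A partition is described by its distinct part sizes $n_1<\dots<n_a$ and their multiplicities. Weighting the partitions with $a$ part sizes by the product of these multiplicities, MacMahon \cite{M} arrived at the series
\[
\mathcal A_a(q):=\sum_{1\le n_1<\dots<n_a}\ \prod_{j=1}^a\frac{q^{n_j}}{(1-q^{n_j})^2},
\]
which for $a=1$ generates the sums of divisors. He also studied the variants in which the $n_j$ are odd, or in which $1-q^{n_j}$ is replaced by $1+q^{n_j}$. Andrews and Rose \cite{AR} showed that $\mathcal A_a$ is quasimodular. Bringmann, Craig, van Ittersum, and Pandey \cite{BCIP} allowed other exponents, and found that the non-modular Eisenstein series of odd weight then appear. Their natural setting is the algebra $\cZ_q$ of \emph{$q$-multiple zeta values}, which is spanned by the series
\[
\sum_{1\le n_1<\dots<n_a}\ \prod_{j=1}^a\frac{q^{r_jn_j}}{(1-q^{n_j})^{k_j}}\qquad(a\ge0,\ 1\le r_j\le k_j)
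\]
and filtered by the \emph{weight} $k_1+\dots+k_a$. These series satisfy many linear relations, and the basic problem is to determine how many.

The expected answer is due to Bachmann and K\"uhn \cite[Conjecture 1.3]{BK}, and extends a conjecture of Okounkov \cite{O}. Let $\Gamma$ be $\SL_2(\Z)$ or $\Gamma(2)$, let $h$ be its number of cusps, and let $\mathsf M$ and $\mathsf S$ be the Hilbert series of its modular forms and cusp forms. Put
\[
\Hi_\Gamma(X):=\frac{\mathsf M(X)}{1-X^2-\frac{hX}{1-X^2}+\big(\mathsf M(X)+\mathsf S(X)-1\big)}.
\]

\begin{conj}[Bachmann--K\"uhn]\label{C:BK}
The Hilbert series of the weight filtration on $\cZ_q$ is
\[
\Hi_{\SL_2(\Z)}(X)=\frac1{1-X-X^2-X^3+X^6+X^7+X^8+X^9}.
\]
\end{conj}

Bachmann and K\"uhn work with an a priori larger space (see \cite{HMW} for the equality of the two), and they verify the conjecture up to weight $7$. There has been much recent progress on the surrounding algebraic structure \cite{BKM,BKw}. In particular, Bachmann and Kanno \cite{BKa} proved that multiple Eisenstein series are graded by weight and form an $\mathfrak{sl}_2$-algebra. Versions of higher level are studied in \cite{Cr,KT,YZ}. To our knowledge, however, an exact dimension formula valid in all weights has not been proved at any level.

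In this paper, we prove such a formula in level two, the level of the variants mentioned above. Let $\cZ_{\le k}$ be the $\Q$-span of the series
\begin{equation}\label{eq:series}
\sum_{\substack{1\le n_1<\dots<n_a\\ n_j\equiv b_j\ (\mathrm{mod}\ 2)}}\ \prod_{j=1}^a\frac{q^{r_jn_j}}{(1-\varepsilon_jq^{n_j})^{k_j}}
\end{equation}
with $a\ge0$, $b_j\in\{0,1\}$, $\varepsilon_j\in\{\pm1\}$, $1\le r_j\le k_j$, and $k_1+\dots+k_a\le k$. By the quasi-shuffle product and partial fractions, $\cZ:=\bigcup_k\cZ_{\le k}$ is a filtered algebra.

\begin{thm}\label{T:dim}
We have
\[
\sum_{k\ge0}\dim_\Q\left(\cZ_{\le k}/\cZ_{\le k-1}\right)X^k=\Hi_{\Gamma(2)}(X)=\frac1{1-3X-X^2+3X^3+2X^4}.
\]
\end{thm}

\begin{example*}
For $k\ge1$, the quotient $\cZ_{\le k}/\cZ_{\le k-1}$ is spanned by the $4\cdot5^{k-1}$ series \eqref{eq:series} of weight $k$ with all $r_j=1$. For $k=1,\dots,8$ its dimension is
\[
3,\quad10,\quad30,\quad89,\quad261,\quad762,\quad2220,\quad6461.
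\]
\end{example*}

Theorem \ref{T:dim} is a $q$-analogue of Deligne's theorem \cite{De} that motivic alternating Euler sums have Hilbert series $1/(1-X-X^2)$. For the Euler sums themselves that theorem gives only an upper bound, whereas Theorem \ref{T:dim} concerns the actual $q$-series.

Our second result explains each term of $\Hi_{\Gamma(2)}$. Throughout, $q:=e^{\pi i\tau}$. We write $M_k$ and $S_k$ for the spaces of modular forms and cusp forms of weight $k$ on $\Gamma(2)$, and $M:=\bigoplus_kM_k$.

\begin{thm}\label{T:structure}
The weight filtration on $\cZ\otimes\C$ comes from an algebra grading. There is a graded Lie algebra $\g$ of derivations of $\cZ\otimes\C$ with the following properties.
\begin{enumerate}
\item The ring of $\g$-invariants is $M$, and $\cZ\otimes\C\cong M\otimes U(\g)^\vee$ as graded algebras, where $U(\g)^\vee$ is the graded dual of the enveloping algebra.
\item A minimal presentation of $\g$ has one generator of weight $2$, three generators in each odd weight, and $\dim M_k+\dim S_k$ relations in each weight $k\ge1$.
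\end{enumerate}
\end{thm}

The Poincar\'e--Birkhoff--Witt theorem then gives the following.

\begin{cor}
The algebra $\cZ\otimes\C$ is a polynomial ring over $M$.
\end{cor}

The Lie algebra $\g$ measures the failure of modularity. It is constructed from the next theorem, in which $\C':=\C\setminus(-\infty,0]$.

\begin{thm}\label{T:trans}
Let $f_1,\dots,f_N$ be a basis of $\cZ_{\le k}$. For each $f\in\cZ_{\le k}$ there are holomorphic functions $h_1,\dots,h_N$ on $\C'$ such that $f(-1/\tau)=\sum_jh_j(\tau)f_j(\tau)$ for $\tau\in\HH$.
\end{thm}

For the odd weight Eisenstein series, this property and the three-term equation used below go back to Lewis--Zagier \cite{LZ} and Bettin--Conrey \cite{BC}. Our proof uses a noncommutative version of Faddeev's quantum dilogarithm, in the spirit of Garoufalidis--Wheeler \cite{GW}. The idea of obtaining a grading from the limit $\tau\mapsto\tau+n$, $n\to\infty$, appears in \cite{BKa}. The lower bound in Theorem \ref{T:dim} starts from Deligne's idea \cite{De} of reducing the depth-graded Lie algebra modulo $2$. His Lie algebra is free. Ours has relations, and it acquires more of them modulo $2$, which have to be compensated for exactly.

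Section \ref{S:prelim} collects what we need on divisor sums, Poincar\'e series, the Ihara bracket, and infinitesimal braids. Section \ref{S:trans} contains the proof of Theorem \ref{T:trans} and the construction of $\g$. In Section \ref{S:main} we bound $\g$ from both sides and deduce Theorems \ref{T:dim} and \ref{T:structure}. Section \ref{S:open} discusses open problems, including Conjecture \ref{C:BK} itself, which we do not prove.

\section{Preliminaries}\label{S:prelim}

\subsection{Divisor sums of level two}
The ring $M$ is freely generated by a basis of $M_2$, and
\[
\mathsf M(X)=\frac1{(1-X^2)^2},\qquad \mathsf S(X)=\frac{X^6}{(1-X^2)^2}.
\]
We write $\Hi(Y)$ for the Hilbert series of a graded space $Y$, and we compare series coefficientwise. With $\Od:=X/(1-X^2)$ we have $\mathsf M-1=2\Od^2-X^2\Od^2$ and $\mathsf S=X^4\Od^2$. Hence
\begin{equation}\label{eq:D}
\Hi_{\Gamma(2)}=\frac{\mathsf M}{\mathsf D},\qquad \mathsf D:=(1-\Od)(1-2\Od)-X^2-X^2\Od^2+X^4\Od^2 .
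\end{equation}

We call the elements of $\mathsf C:=(\Z/2\Z)^2$ \emph{colours}. For $k\in\N$ and $c=(a,e)\in\mathsf C$, let
\[
g_{k,c}(\tau):=\sum_{\substack{m,d\ge1\\ m\equiv a\ (\mathrm{mod}\ 2)}}(-1)^{ed}d^{k-1}q^{md},\qquad g_k:=g_{k,(1,0)}.
\]
These four series have the same span as the three series $\sum_n\sigma_{k-1}(n)q^{jn}$ with $j\in\{1,2,4\}$. The only linear relation among them is
\begin{equation}\label{eq:dist}
\sum_cg_{k,c}=2^kg_{k,0}.
\end{equation}
For every $c$, the function $g_{2,c}+\frac1{24}E_2$ lies in $\C+M_2$. Moreover, $M_2\subset\cZ_{\le2}\otimes\C$.

\subsection{Periods and Poincar\'e series}
In this subsection $k\ge6$ is even, $e\in\{0,1\}$, and $j$ runs over the odd integers with $3\le j\le k-3$. There are $\dim S_k$ of these. For $\phi=\sum a(n)q^n$ let $L(\phi,s):=\sum a(n)n^{-s}$. The next lemma is close to results of Fukuhara and Yang \cite{FY}.

\begin{lem}\label{L:periods}
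The linear forms $\phi\mapsto L(\phi,j+e)$ are a basis of the dual of $S_k$.
\end{lem}
\begin{proof}
Suppose that they all vanish on $\phi$, and put $w:=k-2$. For cusps $\alpha,\beta$ let
\[
r(\alpha,\beta):=\int_\alpha^\beta\phi(\tau)(X\tau+Y)^wd\tau,\qquad r_e(\alpha,\beta):=r(\alpha,\beta)+(-1)^er(-\alpha,-\beta)\big|_{X\mapsto-X}.
\]
By the Eichler--Shimura theorem \cite[Chapter 8]{Sh}, it suffices to show that the modular symbol $r_e$ is a coboundary.

Attach the linear forms $X$, $Y$, $X+Y$ to the cusps $\infty$, $0$, $1$. The reflections in the three sides of this triangle agree modulo $\Gamma(2)$. So the value of $r_e$ on a side has parity $e$ in each of the forms attached to its ends. The three values sum to zero. Setting $X+Y=1$, we get
\[
P(X,1-X)+Q(X)+R(1-X)=0,
\]
where $P=r_e(0,\infty)$, and $Q,R$ have parity $e$ and degree at most $w$.

If $e=0$, then $P=uX^w+vY^w$ by assumption. Then $Q+uX^w$ is invariant under $X\mapsto-X$ and $X\mapsto2-X$, and so is constant. Thus the value on each side is a difference of multiples of the $w$-th powers of its two linear forms, the multiples depending only on the cusps. This says that $r_0$ is a coboundary. If $e=1$, then $P=uXY^{w-1}$. The coefficient of $X^w$ gives $u=0$. Then $Q$ is odd and periodic, so $r_1=0$.
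\end{proof}

Let $\Gamma_\infty$ be the stabilizer of $\infty$ in $\Gamma(2)$. For $f$ of period $2$, put $\mathbb P(f):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma(2)}f|_k\gamma$. The following is an application of Rankin's method; compare \cite{KZ}.

\begin{lem}\label{L:Poincare}
Let $f=\sum_jc_j\big(q\frac d{dq}\big)^eg_{k-2e-j}$. Assume that $\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\big|f|_k\gamma\big|$ has at most polynomial growth on the standard fundamental domain. If $\mathbb P(f+c)=0$ for some constant $c$, then all $c_j$ vanish.
\end{lem}
\begin{proof}
Let $\phi\in S_k$ have real coefficients, and write $\tau=u+iv$. By the assumption,
\[
I(s):=\int_0^\infty\!\!\int_0^2f\,\overline\phi\,v^{k-2+s}\,du\,dv
\]
converges absolutely for $\re s\ge0$. Unfolding gives $I(0)=0$.

For large $\re s$, integrate termwise and use the formula for the coefficients of the Hecke operators $T_m$. Up to a gamma factor and an exponential, $I(s)$ equals
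\[
\sum_jc_j\frac{L(\mathcal T_s\phi,\,j+e+s)}{(1-2^{-j-2s})\zeta(j+2s)},\qquad \mathcal T_s:=\sum_{m\text{ odd}}m^{1+e-k-s}T_m .
\]
The eigenvalues of $T_m$ are $O(m^{(k-1)/2+\varepsilon})$ and $k\ge6$. So $\mathcal T_s$ is an absolutely convergent Euler product for $\re s\ge0$, and $\mathcal T_0$ is invertible. Now let $s\to0$ and apply Lemma \ref{L:periods}.
\end{proof}

\subsection{Words and the Ihara bracket}\label{S:Ihara}
Let $\mathcal W$ be the free $\C$-algebra on letters $t_{k,c}$, with $k\in\N$ and $c\in\mathsf C$. The word $t_{k_1,c_1}\cdots t_{k_r,c_r}$ has \emph{weight} $\sum k_i$ and \emph{depth} $r$. We identify it with a function of $r$ variables $s_i=(b_i,x_i)\in\mathsf C\times\C$. This function equals $\prod x_i^{k_i-1}$ if $b_i=c_i$ for all $i$, and vanishes otherwise. Let $\chi_0,\dots,\chi_3$ be the characters of $\mathsf C$, with $\chi_0$ trivial. The functions $\chi_ix^n$ are a basis in depth one. We distinguish the letter $\chi_0$ from the empty word $1$.

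For $\psi$ of depth $r\ge1$, let $D_\psi$ be the derivation given in depth one by
\[
(D_\psi f)(s_1,\dots,s_{r+1}):=\psi(s_1-s_{r+1},\dots,s_r-s_{r+1})f(s_{r+1})-f(s_1)\psi(s_2-s_1,\dots,s_{r+1}-s_1),
\]
and let $E_\psi w:=D_\psi w+w\psi$. Then $E_\psi1=\psi$ and $[E_\psi,E_{\psi'}]=E_{\{\psi,\psi'\}}$, where $\{\psi,\psi'\}:=E_\psi\psi'-E_{\psi'}\psi$. This is the \emph{Ihara bracket}, or \'Ecalle's ari bracket \cite{Sc}.

For a function $\Theta(s,s')$ put
\[
\langle\Theta\rangle(s_1,s_2):=-\sum_{\pi\in\mathfrak S_3}\sgn(\pi)\,\Theta(v_{\pi(1)},v_{\pi(2)}),\qquad(v_1,v_2,v_3):=(s_1,-s_2,s_2-s_1).
\]
Directly from the definitions, for even functions $f,g$ of depth one,
\begin{equation}\label{eq:alt}
\{f,g\}=\langle f\otimes g\rangle,\qquad \langle\Theta(s,-s-s')\rangle=-\langle\Theta\rangle,\qquad D_f\chi_0=0,\qquad\{f,\chi_0\}=0 .
\end{equation}

For odd $l=n+1$, let $V_l$ be the space of functions $h(c)x^n$ with $\sum_ch(c)=2^lh(0)$. It has the basis
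\begin{equation}\label{eq:v}
v^i_n:=(\chi_i+\kappa_n\chi_0)x^n\quad(i=1,2,3),\qquad\kappa_n:=\frac{2^{n-1}}{1-2^{n-1}} .
\end{equation}
We write $V:=\bigoplus_{l\text{ odd}}V_l$.

\subsection{Infinitesimal braids}
Let $\mathcal F:=\F_2\langle t_1,\dots,t_n\rangle$ with $n\ge3$, and let $\Sigma:=\sum t_i$. For $i\ne j$, let $\vartheta_{ij}=\vartheta_{ji}$ be the derivation which sends $t_i$ and $t_j$ to $[t_i,t_j]$ and kills the other letters. These satisfy the Drinfeld--Kohno relations $[\vartheta_{ij},\vartheta_{kl}]=[\vartheta_{jk},\vartheta_{ij}+\vartheta_{ik}]=0$ for distinct indices \cite{Dr}. Let $\mathfrak t$ be the restricted Lie algebra which they generate. The next lemma is the infinitesimal form of a familiar fact about braids on the sphere.

\begin{lem}\label{L:braid}
An element of $\mathfrak t$ which acts trivially on $\mathcal F/(\Sigma)$ is a linear combination of the derivations $\ad\Sigma^{2^m}$.
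\end{lem}
\begin{proof}
Put $\pi_i:=\sum_{j\ne i}\vartheta_{ij}$. Then $[\vartheta_{jk},\pi_i]=0$ for $i\ne j,k$, and $[\vartheta_{ij},\pi_i]=[\pi_j,\pi_i]$. So our element has the form $\xi+p(\pi_1,\dots,\pi_{n-1})$, where $p$ is a restricted Lie polynomial and $\xi$ involves only the $\vartheta_{ij}$ with $i,j<n$.

On $\mathcal F/(\Sigma)=\F_2\langle t_1,\dots,t_{n-1}\rangle$ it acts as $\xi+\ad p(t_1,\dots,t_{n-1})$. Since $\xi$ kills $\Sigma':=\sum_{i<n}t_i$, the element $p$ commutes with $\Sigma'$. Hence $p=\sum c_m\Sigma'^{\,2^m}$ and $\xi=\sum c_m\Omega^{2^m}$, where $\Omega:=\sum_{i<j<n}\vartheta_{ij}$. The claim follows because $\sum_{i<n}\pi_i=\Omega+\ad\Sigma$ and $\ad\Sigma$ is central.
\end{proof}

\section{Proof of Theorem \ref{T:trans}}\label{S:trans}

From now on we extend scalars in $\cZ$ to $\C$. This does not change dimensions, since the series \eqref{eq:series} have rational coefficients. We work in $\mathcal W$ modulo the words of weight above an arbitrary fixed bound, and we only consider weights up to that bound. All constructions are compatible with increasing it.

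Let $s^{\wt}$ be multiplication by $s^k$ in weight $k$. An operator $g$ which does not lower weights is a sum of components $g_l$ raising the weight by $l$. We put $g[s]:=s^{-\wt}gs^{\wt}=\sum_ls^{-l}g_l$. For $\gamma\in\SL_2(\Z)$, let $\rho_\gamma$ be the automorphism $t_{k,c}\mapsto t_{k,c\gamma}$.

\subsection{A cocycle}
Let $\tau\in\pm\HH$. We use the same letter for a vector $\nu=(m,n)\in\Z^2$ and for the number $m\tau+n$, and we write $\bar\nu\in\mathsf C$ for its colour. Put $o:=(0,1)$. Let $\mathsf t_\nu$ be the automorphism $t_{k,c}\mapsto t_{k,c+\bar\nu}$. For a $\mathcal W$-valued function $f$, set $(\sh_\nu f)(z):=\mathsf t_\nu f(z+\nu)$. The rational functions
\[
\varphi_k(\zeta):=\frac{(-1)^k}{(k-1)!}\sum_{d\ge1}d^{k-1}\zeta^d
\]
satisfy $\varphi_k(e^u)=u^{-k}+O(1)$.

For a primitive vector $\lambda$, choose $\lambda'$ with $\det(\lambda',\lambda)=1$. With $\zeta:=e^{\pi iz/\lambda}$, define
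\[
T_\lambda(z):=1+\sum_{k\ge1}\lambda^{-k}\big(t_{k,0}\varphi_k(\zeta)+t_{k,\bar\lambda}\varphi_k(-\zeta)\big),\qquad
P_\lambda:=\begin{cases}\cdots(\sh_{2\lambda'}T_\lambda)(\sh_{\lambda'}T_\lambda)&(\tau\in\HH),\\
\cdots(\sh_{-\lambda'}T_\lambda)^{-1}\,T_\lambda^{-1}&(\tau\in-\HH).\end{cases}
\]
In both cases $P_\lambda\to1$ as $\zeta\to0$, and
\begin{equation}\label{eq:diff}
\sh_\lambda T_\lambda=T_\lambda,\qquad\sh_\lambda P_\lambda=P_\lambda,\qquad\sh_{-\lambda'}P_\lambda=P_\lambda T_\lambda .
\end{equation}
The functions $\varphi_1,\dots,\varphi_k$ have the same span as the $\zeta^r/(1-\zeta)^k$ with $1\le r\le k$. So for $\tau\in\HH$, the coefficients of $P_o(0)$ of weight at most $k$ span $\cZ_{\le k}$.

A meromorphic germ $f$ at $0$ whose weight zero part is $1$ has a unique Birkhoff factorization $f=f_-f_+$. Here $f_-\in1+z^{-1}\mathcal W[z^{-1}]$, the factor $f_+$ is holomorphic, and both have weight zero part $1$. The poles of $P_\lambda$ are the points $\nu=m\lambda'+n\lambda$ with $m<0$ if $\tau\in\HH$, and with $m\ge0$ if $\tau\in-\HH$. By \eqref{eq:diff}, the factor $F_\lambda:=(\sh_\nu P_\lambda)_-$ is the same for all these $\nu$.

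Let $\alpha_\lambda$ be the algebra automorphism, commuting with all $\mathsf t_\nu$, such that
\[
\alpha_\lambda\Big(1+\sum_kt_{k,0}(\pi iz)^{-k}\Big)=F_\lambda^{\pm1}\qquad(\tau\in\pm\HH).
\]
Define the operator $\mathbf g_\lambda(\tau):w\mapsto\alpha_\lambda(w)\,(P_\lambda)_+(0)$. If $\gamma$ has rows $\lambda',\lambda$, then rescaling $z$ gives
\begin{equation}\label{eq:equiv}
\mathbf g_\lambda(\tau)=\rho_\gamma\,\mathbf g_o(\gamma\tau)[\lambda]\,\rho_\gamma^{-1}.
\end{equation}
The entries of $\mathbf g_o$ are power series in $e^{\pm\pi i\tau}$ with polynomially bounded coefficients. Every word in $\alpha_\lambda(t_{k,c})-t_{k,c}$ has depth at least two and contains a letter of weight at least $k$. Hence $\mathbf g_\lambda$ is unipotent, and its component of weight $l\ge1$ raises the depth by an amount between $1$ and $l$.

\begin{lem}\label{L:depthone}
For $\tau\in\pm\HH$, the part of $\mathbf g_o(\tau)$ which raises the depth by one is $\pm E_{\psi(\pm\tau)}$ plus a constant operator, where
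\[
\psi(\tau):=\sum_{k,c}\frac{(-1)^k}{(k-1)!}\,g_{k,c}(\tau)\,t_{k,c}.
\]
\end{lem}
\begin{proof}
Put $u:=\pi iz$. Write $T_o=1+t+r$, where $t$ is the principal part at $0$. As a function, $t$ is $1/(u-x)$ in colour $0$. For $\tau\in\HH$, the depth one part of $P_o$ is the function $p=\psi(\tau)(c,x-u)$. The depth two part of $F_o=(P_oT_o)_-$ is the principal part of $[p,t]-tr$. This is $D_{\psi(\tau)}t$ plus a term independent of $\tau$, which gives the claim. For $\tau\in-\HH$ the same calculation applies to $F_o^{-1}$, with $p$ the depth one part of $P_oT_o$.
\end{proof}

Put $\Psi(\lambda,\mu):=\mathbf g_\lambda\mathbf g_\mu^{-1}$. Call a basis $(\lambda,\mu)$ of $\Z^2$ \emph{positive} or \emph{negative} according to the sign of $\det(\mu,\lambda)$. By \eqref{eq:equiv}, for a basis we have
\[
\Psi(\lambda,\mu)=\Psi^\pm(w)[\lambda],\qquad w:=\mu/\lambda,
\]
where the function $\Psi^\pm$ depends only on the sign of the basis and on the colours $\bar\lambda,\bar\mu$.

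\begin{prop}\label{P:cut}
The functions $\Psi^\pm$ extend holomorphically from $\C\setminus\R$ to $\C'$.
\end{prop}
\begin{proof}
It suffices to treat $\lambda=o$ and $\mu=(1,0)$, so that $w=\tau$. Let $\re\tau>0$ and $T:=T_o$. We first construct a function $\Phi(z)$, holomorphic in $\tau$ and in the strip $-\re\tau<\re z<1$, such that $\sh_{-\tau}\Phi=\Phi T$. In addition, $\Phi-1$ will decay exponentially as $\im z\to\infty$ and grow at most polynomially as $\im z\to-\infty$.

Write $\Phi(T-1)=R^++R^-$ with $\mathsf t_\tau R^\pm=\pm R^\pm$. Define $\Phi$ by induction on the weight through
\[
\Phi(z)=1+\frac1\tau\int_{c-i\infty}^{c+i\infty}\frac{R^+(v)+e^{\pi i(v-z)/\tau}R^-(v)}{1-e^{2\pi i(v-z)/\tau}}\,dv,\qquad 0<c<1,\quad c-\re\tau<\re z<c .
\]
The kernel is bounded as $\im(v-z)\to\infty$ and decays exponentially as $\im(v-z)\to-\infty$. This gives convergence and the growth conditions. The function $\sh_{-\tau}\Phi$ is given by the same integral along a line to the left of $z$. The residue at $v=z$ therefore gives the difference equation, which in turn continues $\Phi$ meromorphically to $\C$.

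The function $\widetilde T:=\Phi(\sh_1\Phi)^{-1}=\Phi T(\sh_{1-\tau}\Phi)^{-1}$ is invariant under $\sh_\tau$. The two expressions show that its only pole in $-\re\tau<\re z\le0$ is $z=0$. By the growth conditions, it is a rational function of $e^{\pi iz/\tau}$ which equals $1$ at $0$ and is regular at $\infty$. Hence $\widetilde T=\beta(T_\mu)$ for a unipotent automorphism $\beta$ which commutes with the $\mathsf t_\nu$ and is holomorphic in $\tau$.

Now let $\tau\notin\R$. By \eqref{eq:diff}, the function $\beta(P_\mu)\Phi P_\lambda^{-1}$ is invariant under $\sh_1$ and $\sh_\tau$, and so is elliptic. It tends to $1$ along vertical lines in the strip, so it equals $1$. Thus $P_\lambda=\beta(P_\mu)\Phi$.

The strip contains $0$, and it contains a common pole of $P_\lambda$ and $P_\mu$, namely $1-\tau$ if $\tau\in\HH$ and $0$ if $\tau\in-\HH$. Comparing Birkhoff factors there gives $\alpha_\lambda=\beta\alpha_\mu$ and $(P_\lambda)_+(0)=\beta((P_\mu)_+(0))\Phi(0)$. So in both half-planes $\Psi(\lambda,\mu)$ is the operator $v\mapsto\beta(v)\Phi(0)$, which is holomorphic for $\re\tau>0$.
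\end{proof}

\subsection{Asymptotic behaviour}
All estimates in $w$ are uniform for $|w|\ge1$ in closed subsectors of $\C'$, and they hold for every $\varepsilon>0$.

\begin{lem}
We have $\Psi^\pm(w)=h^\pm w^{\pm\xi}+O(|w|^{\varepsilon-1})$. Here $h^\pm$ are unipotent, $\xi$ has weight one, and all three depend only on $\bar\lambda$.
\end{lem}
\begin{proof}
Passing from $\mu+2\lambda$ to $\mu$ through $\mu+\lambda$ gives $\Psi^\pm(w)=\Psi^\pm(w+2)B(w)$. By Proposition \ref{P:cut}, $B$ is holomorphic on $\C'$ and at $\infty$, and its component of weight $l$ is $O(|w|^{-l})$. So $B(w)=1\mp2\xi/w+O(|w|^{-2})$ with $\xi$ of weight one. The same $\xi$ serves for both signs, because reversing a basis inverts $\Psi$.

Therefore $Y(w):=\lim_n(2n)^{\pm\xi}B(w+2n-2)\cdots B(w)$ exists on $\C'$ and equals $w^{\pm\xi}+O(|w|^{\varepsilon-1})$. The function $\Psi^\pm Y^{-1}$ has period $2$, and so is entire. By \eqref{eq:equiv} and the polynomial bound for the coefficients of $\mathbf g_o$, it has polynomial growth in vertical strips. Hence it is constant. Finally, $\Psi(\mu+\lambda,\mu)=(1+O(|w|^{-1}))[\lambda]$, which shows independence of $\bar\mu$.
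\end{proof}

We now normalize by setting $\mathbf G_\lambda:=h^+_{\bar\lambda}[\lambda]^{-1}\mathbf g_\lambda$, and we redefine $\Psi(\lambda,\mu):=\mathbf G_\lambda\mathbf G_\mu^{-1}$. Everything above remains valid for $\mathbf G$. For each of the three colours $a\ne0$ we obtain operators $\xi_a$ and $W_a$ such that, for positive bases,
\begin{equation}\label{eq:asym}
\Psi(\lambda,\mu)=\begin{cases}\big(w^{\xi_{\bar\lambda}}+O(|w|^{\varepsilon-1})\big)[\lambda]&\text{if }w=\mu/\lambda\text{ has }|w|\ge1,\\
\big(w^{\xi_{\bar\mu}}W_{\bar\mu}+O(|w|^{\varepsilon-1})\big)[\mu]&\text{if }w=\lambda/\mu\text{ has }|w|\ge1.\end{cases}
\end{equation}

\begin{lem}\label{L:wall}
We have $\xi_a\ne0$, $[\xi_a,W_a]=0$, and $\log W_a=\sum_{l\text{ odd}}\sigma_{l,a}$ with $\sigma_{l,a}$ of weight $l$.
\end{lem}
\begin{proof}
If $\xi_a=0$, then $\tau^{-1}g_{1,0}(-1/\tau)$ would be bounded as $\tau\to i\infty$, by Lemma \ref{L:depthone}. This contradicts $\sum_n\sigma_0(n)e^{-nt}\sim t^{-1}\log(1/t)$.

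Next, $\mathbf G_{-\nu}=\mathbf G_\nu[-1]$, and so $\Psi(-\mu,\mu)\cdot\Psi(-\mu,\mu)[-1]=1$. Take $\mu=(1,0)$ and $\tau\to\pm i\infty$, and omit the index $\bar o$. By \eqref{eq:asym}, $\Psi(-\mu,\mu)=(-\tau)^\xi W\tau^\xi+O(|\tau|^{\varepsilon-1})$. In the limit,
\[
e^{\mp\pi i\xi}\,W\,e^{\pm\pi i\xi}=W[-1]^{-1}
\]
for both choices of sign. So $W$ commutes with $e^{2\pi i\xi}$, hence with $\xi$, and $W[-1]=W^{-1}$. The other colours follow by conjugating with $\rho_\gamma$.
\end{proof}

\subsection{The action on $\cZ$}
Put $\mathcal G(\tau):=\mathbf G_o(\tau)1$ for $\tau\in\HH$. Let $\cZ_k$ be the span of its coefficients of weight $k$, so that $\cZ_{\le k}=\cZ_0+\dots+\cZ_k$. If $\gamma$ has bottom row $\lambda$, then \eqref{eq:equiv} gives
\begin{equation}\label{eq:trans}
\mathcal G(\gamma\tau)=\lambda^{\wt}\rho_\gamma^{-1}\Psi(\lambda,o)\,\mathcal G(\tau).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:trans}]
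Take $\gamma\tau=-1/\tau$ in \eqref{eq:trans} and apply Proposition \ref{P:cut}.
\end{proof}

Let $\g=\bigoplus_{l\ge1}\g_l$ be the Lie algebra generated by the weight components of all values of the $\log\Psi(\lambda,\mu)$. It contains the $\xi_a$ and the $\sigma_{l,a}$.

\begin{prop}\label{P:action}
The spaces $\cZ_k$ form an algebra grading of $\cZ$. The Lie algebra $\g$ acts on $\cZ$ by derivations, and its ring of invariants is $M$, with $M_k\subset\cZ_k$.
\end{prop}
\begin{proof}
Write the case $\gamma\tau=-1/\tau$ of \eqref{eq:trans} as $\mathcal G(-1/\tau)=J(\tau)\mathcal G(\tau)$, where $J(s)=s^{\wt}\rho^{-1}\Psi^+(s)^{-1}$. Write also $\mathcal G(\tau+1)=\rho'\mathcal G(\tau)$. Let $\mathbb A$ be the Zariski closure of the group generated by $\rho'$ and the $J(s)$, $s\in\C'$.

Let $p$ be a polynomial which vanishes on all values of $\mathcal G$. Then $s\mapsto p(J(s)\mathcal G(\tau))$ vanishes on $\tau+2\N$ and has polynomial growth in a right half-plane. By Carlson's theorem it vanishes identically. Thus $\mathbb A$ preserves the polynomial relations among the coefficients of $\mathcal G$, and so acts on $\cZ$ by algebra automorphisms.

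For $g\in\mathbb A$, \eqref{eq:asym} gives $J(s)^{-1}gJ(s)=s^\xi\rho g_0\rho^{-1}s^{-\xi}+O(s^{\varepsilon-1})$ as $s\to\infty$. A polynomial in $\log s$ which tends to zero is zero. Applying this to the equations of $\mathbb A$ gives $\rho g_0\rho^{-1}\in\mathbb A$. Taking for $g$ the values of $J$, we find that $\mathbb A$ contains $\rho$, all $s^{\wt}$, and all $\Psi^+(s)$. It therefore contains all $\rho_\gamma$ and all $\Psi(\lambda,\mu)$. This gives the grading and the action of $\g$.

By \eqref{eq:trans}, an invariant element of $\cZ_k$ transforms with weight $k$ under $\Gamma(2)$. Its coefficients are polynomially bounded, so it lies in $M_k$. Conversely, by Carlson's theorem again, $J(s)$ acts on $M_2\subset\cZ$ as $s^2$ times the slash operator. Hence $\mathbb A$ acts on $M_2$ through scalars times a finite group. So $\g$ kills $M_2$, and $s^{\wt}$ acts on it by $s^2$. As $M_2$ generates $M$, the proof is complete.
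\end{proof}

\section{Proofs of Theorems \ref{T:dim} and \ref{T:structure}}\label{S:main}

\subsection{Generators}
We view the $\Psi(\lambda,\mu)\in\exp\g$ as elements of $U(\g)$. The following lemma expresses them as sums over the cusps.

\begin{lem}\label{L:Farey}
Let $|\re\tau|\le1$ and $|\im\tau|\ge\frac12$.
\begin{enumerate}
\item We have $\mathbf G_\nu^{\pm1}\ll(|\nu|+|\tau|)^\varepsilon$, uniformly in $\nu$ and $\tau$.
\item Let $\omega$ be a linear form on $U(\g)$ which vanishes on $U(\g)\g_1+U(\g)\g_2$. For a positive basis $(\lambda,\mu)$,
\[
\omega\big(\Psi(\lambda,\mu)-1\big)=\sum_\nu\omega\Big(\Psi(\lambda,\nu)\big(1-W_{\bar\nu}[\nu]^{-1}\big)\Big),
\]
where $\nu$ runs over the primitive vectors $m\lambda+n\mu$ with $m\ge0$ and $n\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The continued fraction algorithm joins $\pm o$ to $\nu$, inside one quadrant, by a chain of logarithmically many bases. By \eqref{eq:asym}, each step is bounded by a power of $\log(2+|\nu|+|\tau|)$. By unipotence, so is the product.

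(2) Subdivide the sector by the vectors $\nu$ with $m+n\le Q$. Then $\Psi(\lambda,\mu)-1$ is the sum of $\Psi(\lambda,\nu'')-\Psi(\lambda,\nu')$ over consecutive vectors $\nu',\nu''$. Each such pair is a positive basis whose longer vector has size $\gg Q$. Let $\nu$ be the shorter one, and insert \eqref{eq:asym}.

The form $\omega$ kills right multiples of elements of weight $1$ or $2$. So the main term is $0$ if $\nu=\nu'$, and it is the stated summand if $\nu=\nu''$. The error is $O(|\nu|^{\varepsilon-3}(|\nu|/Q)^{1/2})$. These errors add up to $O(Q^{-1/2})$, and the stated series converges absolutely. Let $Q\to\infty$.
\end{proof}

We say that an element of $\g$ has \emph{leading term} $\psi$ if the part which raises the depth by one is $E_\psi$. For $\nu=(m,n)$ put $\theta_\nu:=m/(m\tau+n)$, so that $\theta_\mu-\theta_\lambda=\det(\mu,\lambda)/(\lambda\mu)$.

\begin{prop}\label{P:gens}
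The Lie algebra $\g$ is generated by $\g_1=\{E_\psi:\psi\in V_1\}$, one element $\delta$ of weight $2$, and the $\sigma_{l,a}$ with $l\ge3$ odd. For each such $l$, the leading terms of the $\sigma_{l,a}$ are a basis of $V_l$. The leading term of $\delta$ is a nonzero multiple of $\chi_0x$. Modulo $[\g_1,\g_1]$, the weight two part of $\log\Psi(\lambda,\mu)$ is $(\theta_\mu-\theta_\lambda)\delta$.
\end{prop}
\begin{proof}
By Lemma \ref{L:Farey}\,(2), a character of $\g$ of weight at least $3$ which kills all $\log W_a$ is zero. This gives the generators in weights at least $3$.

Let $\omega$ be a character of weight $2$. Then $f(\lambda,\mu):=\omega(\log\Psi(\lambda,\mu))$ is an additive cocycle, and $f(-\lambda,-\mu)=f(\lambda,\mu)$. Hence $f(\mu,-\mu)=0$ and $f(\lambda,\mu)=f(\lambda,-\mu)$. By Proposition \ref{P:cut}, for a positive basis $\lambda^2f(\lambda,\mu)$ is then a holomorphic function of $w=\mu/\lambda\in\C^\times$. By \eqref{eq:asym} and Lemma \ref{L:wall}, it is $O(|w|^{-1/2})$ at $\infty$ and $O(|w|^{-3/2})$ at $0$. So $f(\lambda,\mu)=c_{\bar\lambda,\bar\mu}/(\lambda\mu)$. Additivity for $\lambda,\lambda+\mu,\mu$ shows that all the constants agree. This defines $\delta$. Its leading term follows from Lemma \ref{L:depthone} and the transformation law of $E_2$.

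Now let $l$ be odd, and consider the parts of weight $l$ and depth one. By Lemma \ref{L:depthone} and \eqref{eq:dist}, that of $\Psi(\lambda,\mu)$ is congruent modulo $E_{V_l}$ to $c_{\bar\lambda}\lambda^{-l}-c_{\bar\mu}\mu^{-l}$, with constant operators $c_a$. The normalization \eqref{eq:asym} forces $c_a\in E_{V_l}$. So the leading terms of $\g_l$ lie in $V_l$.

Conversely, suppose that a linear form on the operators of weight $l$ and depth one kills these leading terms. Its value on $\mathbf G_\nu$ is then independent of $\nu$, and it changes sign with $\nu$. So it is zero. Since \eqref{eq:dist} is the only relation among the $g_{l,c}$, the form kills $E_{V_l}$. Thus the leading terms of $\g_l$ fill $V_l$. Finally, the elements of $\g_1$ raise the depth by exactly one.
\end{proof}

\subsection{A Lie algebra in characteristic two}\label{S:two}
Let $\cO_0:=\F_2[\chi_1,\chi_2,z]/(\chi_1^2-1,\chi_2^2-1)$ and $\cO:=\cO_0[y]/(y^2)$. We write $\chi_0$ for the unit of $\cO$, and $\chi_3:=\chi_1\chi_2$. We treat the elements of $\cO$ as functions of a variable $s=-s$, with the $\chi_i$ multiplicative and $z,y$ additive. Later, $z$ and $y$ will stand for $x^2$ and $x$. Accordingly, $\chi_iz^jy^e$ has weight $2j+e+1$. By \emph{degree} we mean degree in $y$.

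The formulas of Subsection \ref{S:Ihara} define $D_\psi$, $E_\psi$, and the Ihara bracket on the tensor algebra $T(\cO)$. All functions are now even. Put
\[
a_j:=\chi_1z^j,\qquad b_j:=\chi_2z^j,\qquad c_j:=\chi_3z^j,\qquad A_j:=a_jy,\qquad B_j:=b_jy\qquad(j\ge0).
\]
Let $\mathfrak l$ be the Lie algebra generated by the $a_j,b_j,A_j,B_j$. Let $\mathfrak h$ be the one generated by $y$ and the $c_j$. Let $\mathfrak U$ be the one generated by both. Subscripts on these three algebras denote the degree. Put $U_0:=U(\mathfrak U_0)$.

For $Q\in\F_2[z,y]/(y^2)$ write $Q(s+s')=\sum Q'(s)Q''(s')$. Then \eqref{eq:alt} gives
\begin{equation}\label{eq:rewrite}
\{f,\chi_iQ\}=\sum\{f\chi_iQ',\chi_iQ''\}\qquad(f\in\cO).
\end{equation}
In particular $\mathfrak h$ normalizes $\mathfrak l$, and $\{y,A_j\}=\{y,B_j\}=0$.

\begin{lem}\label{L:U}
\begin{enumerate}
\item The Lie algebras $\mathfrak l$ and $\mathfrak h$ are free on the given generators, and $\mathfrak U=\mathfrak l\rtimes\mathfrak h$.
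\item Let $U_0$ act on $T(\cO_0)$ through $E$. Then $u\mapsto u\cdot1$ is an injection $U_0\to T(\cO_0)/(\chi_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We use \'Ecalle's swap. Put $s_{r+1}:=0$. For characters $\chi^{(i)}$, rewrite the function $\prod_{i=1}^r\chi^{(i)}(s_i)Q_i(s_i+s_{i+1})$ as the word
\[
(\zeta_1Q_1)\cdots(\zeta_rQ_r),\qquad\zeta_i:=\chi^{(1)}\cdots\chi^{(i)}.
\]
We call $\zeta$ the \emph{label} of the letter $\zeta Q$. On these words, $E_{\chi P}$ is left multiplication by $\chi P$ plus the derivation $\zeta Q\mapsto\sum[\zeta\chi PQ',\zeta Q'']$. So the letters with a given label generate an invariant ideal.

First keep only the labels $\chi_1$ and $\chi_2$. Then the generators of $\mathfrak l$ act by left multiplication, and $\mathfrak h$ kills $1$. Hence $\mathfrak l$ is free.

Next keep only the label $\chi_3$. Then $\mathfrak l$ acts as zero, $c_j$ acts by left multiplication, and $y$ acts as a derivation. The element $(\ad y)^nc_j$ acts by left multiplication by $\partial^j(\ad\chi_3y)^n\chi_3$, where $\partial$ is the derivation which multiplies a letter by $z$. These Lie polynomials are linearly independent, and each of their words contains exactly one letter of degree zero. By Lazard elimination \cite{Re} they generate a free Lie algebra. Hence $\mathfrak h$ is free and meets $\mathfrak l$ trivially.

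(2) The map is a morphism of coalgebras, with the letters primitive. So if it has a kernel, then the kernel contains a nonzero primitive element $u$ of some depth $r$. Such a $u$ lies in the restricted Lie algebra generated by $\mathfrak U_0$. Since $E_\psi^2=E_{E_\psi\psi}$, it acts as $E_\psi$, where $\psi:=u\cdot1\in(\chi_0)$.

Take $n\ge2r+2$. Map $T(\cO_0)$ to $\cO_0^{\otimes n}\otimes\mathcal F$ by $f\mapsto\sum_if(s_i)t_i$. Then $\chi_0\mapsto\Sigma$, and $D_f$ corresponds to $\sum_{i<j}f(s_i+s_j)\vartheta_{ij}$. Hence $D_\psi$ corresponds to an element of $\cO_0^{\otimes n}\otimes\mathfrak t$, namely
\[
t_j\mapsto\sum_{i_1,\dots,i_r}\psi(s_{i_1}+s_j,\dots,s_{i_r}+s_j)\,[t_{i_1}\cdots t_{i_r},t_j].
\]
This derivation is trivial modulo $\Sigma$. By Lemma \ref{L:braid} it is a multiple of $\ad\Sigma^r$. Comparing coefficients for two disjoint sets of indices shows that the function $\psi$ is constant. Thus $\psi$ vanishes in both quotients used in (1).

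Write $u=u'+u''$ with $u'\in U(\mathfrak l_0)$ and $u''\in U(\mathfrak h_0)$ primitive. The second quotient gives $u''=0$, and the first gives $u'=0$. This is a contradiction.
\end{proof}

Let $\mathfrak d$ be the span of the $A_j$ and $B_j$, and let $\mathfrak e$ be the span of the $\{B_i,A_j\}$. Using the adjoint action, put $\mathfrak p:=U_0y\subset\mathfrak U_1$ and $\mathfrak q:=U_0\mathfrak e\subset\mathfrak U_2$.

\begin{lem}\label{L:pq}
We have $\mathfrak p\cong U_0$, $\ \mathfrak q\cong U_0\otimes\mathfrak e$, and $\mathfrak q\cap\{\mathfrak p,\mathfrak p\}=0$.
\end{lem}
\begin{proof}
The space $\mathfrak l_1$ is the free $U(\mathfrak l_0)$-module on $\mathfrak d$, and $\mathfrak q\subset\mathfrak l_2\subset\mathfrak l_1\otimes\mathfrak l_1$. The last module is free over $U(\mathfrak l_0)$, with coinvariants $\mathfrak d\otimes\mathfrak l_1$. For the second claim it therefore suffices to show that $U(\mathfrak h_0)\otimes\mathfrak e$ injects into these coinvariants.

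Discard the terms which contain some $a_j$, or two of the $A_j$. They span a space stable under $\mathfrak h_0$. Encode $B_i\otimes b_{j_1}\cdots b_{j_r}A_j$ by the monomial $z_0^iz_1^{j_1}\cdots z_r^{j_r}z_{r+1}^j$. By \eqref{eq:rewrite}, the terms of this shape in $c_{j_r}\cdots c_{j_1}\{B_i,A_j\}$ give
\[
z_0^iz_1^{j_1}\cdots z_r^{j_r}(z_1+\dots+z_{r+1})^j .
\]
These polynomials are linearly independent, as required.

For the other two claims, consider the quotient $\mathcal Q$ of $T(\cO)$ by the relations $\chi_0=0$ and $fy=f(0)y$ for $f\in\cO_0$. It is the free product of $T(\cO_0)/(\chi_0)$ and the polynomial ring on the letter $y$. The derivations $D_\psi$, $\psi\in\mathfrak U$, descend to $\mathcal Q$.

Let $\psi=\{B_i,A_j\}$. Then
\[
\psi(s_1+s_3,s_2+s_3)=(y_1y_2+y_1y_3+y_2y_3)\cdot\{b_i,a_j\}(s_1+s_3,s_2+s_3).
\]
The last factor is a sum over the permutations of $s_1,s_2,s_3$, so it vanishes when two of them agree. In $\mathcal Q$ a factor $y_m$ sets $s_m=0$. Hence $\mathfrak e$, and with it $\mathfrak q$, acts on $\mathcal Q$ as zero.

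On the other hand, $D_yf=[y,f]+[\chi_0,yf]$, so $y$ acts on $\mathcal Q$ as $\ad y$. Also $D_fy=[f,y]$ in $\mathcal Q$ for $f\in\cO_0$. By induction, $uy\in\mathfrak p$ acts as the inner derivation of $\ad(u\cdot1)y$, where $\ad$ is extended multiplicatively to words. The elements $\ad(w)y$, for $w$ in a basis of $T(\cO_0)/(\chi_0)$, freely generate a Lie algebra. By Lemma \ref{L:U}\,(2), it follows that $\mathfrak p\cong U_0$ and that $\Lambda^2\mathfrak p$ acts faithfully on $\mathcal Q$. This proves the lemma.
\end{proof}

\begin{prop}\label{P:two}
Let $\mathfrak u\subset\mathfrak U$ be generated by $\mathfrak U_0$, $y$, and $\mathfrak e$. Then $\Hi(U(\mathfrak u))\ge1/\mathsf D$.
\end{prop}
\begin{proof}
Let $\mathcal U$ be the enveloping algebra of $\mathfrak U_{>0}$, and let $\mathcal U'$ be its subalgebra generated by $\mathfrak p$ and $\mathfrak q$. Then $\Hi(U(\mathfrak u))=\Hi(U_0)\Hi(\mathcal U')$, and $1/\Hi(U_0)=(1-\Od)(1-2\Od)$.

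By Lemma \ref{L:U}\,(1), $\mathfrak U$ is presented by the relations \eqref{eq:rewrite} which describe the action of $\mathfrak h$ on $\mathfrak l$. The only ones of degree above one are $\{y,\mathfrak d\}=0$. Hence $\mathcal U$ is the quotient of $T(\mathfrak U_1)$ by the $U_0$-translates of the tensors $d\otimes y+y\otimes d$ with $d\in\mathfrak d$.

Put $\mathfrak m:=\mathfrak U_1/\mathfrak p$, which contains $\mathfrak d$. Since $\mathfrak p$ is free on $y$, for every $U_0$-module $Y$ we have a bijection
\begin{equation}\label{eq:untwist}
U_0\otimes Y\to Y\otimes\mathfrak p,\qquad u\otimes v\mapsto u(v\otimes y).
\end{equation}
So the relations of $\mathcal U$ project injectively to $\mathfrak m\otimes\mathfrak p$, with image $R:=U_0(\mathfrak d\otimes y)$. Put $N:=(\mathfrak m\otimes\mathfrak p)/R$.

Choose a splitting $\mathfrak U_1=\mathfrak m\oplus\mathfrak p$. Each monomial then has a \emph{type}, which is a word in two symbols $m>p$. Filter each degree of $\mathcal U$ by the lexicographic order of types. The leading terms of the relations all have type $mp$, so they do not overlap. By the diamond lemma \cite{Be}, $\operatorname{gr}\mathcal U=T(\mathfrak m\oplus\mathfrak p)/(R)$. Its component of a given type is a tensor product, with a factor $N$ for each occurrence of $mp$ and a factor $\mathfrak m$ or $\mathfrak p$ for each remaining symbol.

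Let $\bar{\mathfrak q}$ and $\mathfrak q'$ be the image and the kernel of $\mathfrak q\to\mathfrak m\otimes\mathfrak m$. The algebra $\operatorname{gr}\mathcal U'$ contains the following four subspaces.
\begin{itemize}[leftmargin=*]
\item In type $p$ it contains $\mathfrak p$.
\item In type $mm$ it contains $\bar{\mathfrak q}$.
\item In type $mp$ it contains a copy of $\mathfrak q'$. Indeed, an element of $\mathfrak q'$ which vanishes in $N$ lies in $\mathfrak p\,\mathfrak U_1$. As it also vanishes in the symmetric square of $\mathfrak U_1$, it lies in $\{\mathfrak p,\mathfrak p\}$. So it is zero by Lemma \ref{L:pq}.
\item In type $mmp$ it contains the image of $\bar{\mathfrak q}\otimes\mathfrak p\to\mathfrak m\otimes N$. By \eqref{eq:untwist}, the kernel of this map is isomorphic to $U_0\otimes(\bar{\mathfrak q}\cap(\mathfrak m\otimes\mathfrak d))$. The tensors in $\bar{\mathfrak q}$ are symmetric, so the intersection lies in $\mathfrak d\otimes\mathfrak d$. It is therefore the depth two part of $\bar{\mathfrak q}$, which is $\mathfrak e$.
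\end{itemize}

A type has at most one decomposition into blocks $p$, $mm$, $mp$, $mmp$ in which the block $mm$ is never followed by the block $p$. In such a decomposition no occurrence of $mp$ meets two blocks. So the corresponding product of our four subspaces is a tensor product. Summing over all these decompositions gives
\[
\Hi(\mathcal U')\ge\frac1{1-\Hi(\mathfrak p)-\Hi(\mathfrak q)+\Hi(\mathfrak p)\Hi(\mathfrak e)} .
\]
Now insert $\Hi(\mathfrak p)=X^2\Hi(U_0)$, $\Hi(\mathfrak q)=\Hi(\mathfrak e)\Hi(U_0)$, and $\Hi(\mathfrak e)=X^2\Od^2$, and compare with \eqref{eq:D}.
\end{proof}

\subsection{The Lie algebra of leading terms}
We return to characteristic zero. Let $\bar\g$ be the Lie algebra generated by $V$ and $\chi_0x$ under the Ihara bracket. It is defined over $\Q$. Let $\bar I^{(r)}_k$ be the space of relations of length $r$ and weight $k$ among its generators.

\begin{prop}\label{P:lead}
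\begin{enumerate}
\item We have $\Hi(U(\bar\g))\ge1/\mathsf D$.
\item For $k\ge1$ we have $\dim\bar I^{(2)}_k\le\dim M_k$. For even $k\ge4$ we have $\dim\bar I^{(3)}_k\le\dim S_k+\dim M_{k-2}$.
\item Suppose that equality holds throughout {\rm(2)}. Let $\mathfrak a$ be the Lie algebra with the same generators, defined by the relations counted in {\rm(2)}. Then $\Hi(U(\mathfrak a))\le1/\mathsf D$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a function \emph{integral} if it is a polynomial over $\Z_{(2)}$ in the characters and the $x_i$. Reduce integral functions modulo $2$, and filter the monomials by the number of odd exponents. The associated graded object is $T(\cO)$ with its Ihara bracket.

For $n\ge2$, the number $\kappa_n$ in \eqref{eq:v} has $2$-adic valuation $n-1$. So $v^1_n,v^2_n,v^3_n$ reduce to $a_{n/2},b_{n/2},c_{n/2}$, and $\chi_0x$ reduces to $y$. By \eqref{eq:alt}, the letter $\chi_0$ commutes with $V$, and modulo $2$ with every letter. We may therefore replace $\kappa_0=1$ by $\kappa_0=0$ in what follows.

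(1) By Proposition \ref{P:two}, it suffices to obtain $\mathfrak e$ from integral elements of $\{V,V\}$. Let $m\ge0$ and $n\ge2$ be even. Put $\mu:=2\kappa_m/(1-\kappa_m)$ and $f:=\chi_2+\mu\chi_1$. Then $\mu$ is even, and
\[
\tilde v:=v^3_m+v^2_m+\mu v^1_m=(f+f\chi_1)x^m .
\]
By \eqref{eq:alt}, we have $\{\tilde v,\chi_1x^n\}=-\sum_{l\ge1}\binom nl\langle fx^{m+l}\otimes\chi_1x^{n-l}\rangle$. Define
\[
\eta_{m,n}:=\frac1n\{\tilde v,v^1_n\}+\sum_{\substack{l\ge2\\ l\text{ even}}}\frac1n\binom nl\{v^2_{m+l}+\mu v^1_{m+l},\,v^1_{n-l}\}.
\]

We have $\frac1n\binom nl=\frac1l\binom{n-1}{l-1}$, and for $l<n$ this equals $\frac1{n-l}\binom{n-1}l$. Hence $\frac{\kappa_n}n$, $\frac{\kappa_{m+l}}n\binom nl$, and $\frac{\kappa_{n-l}}n\binom nl$ lie in $\Z_{(2)}$. It follows that
\[
\eta_{m,n}=-\sum_{l\text{ odd}}\frac1l\binom{n-1}{l-1}\langle fx^{m+l}\otimes\chi_1x^{n-l}\rangle+(\text{brackets of even integral functions}).
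\]
So $\eta_{m,n}$ is integral. Modulo $2$, the last term involves only even exponents. The image of $\eta_{m,n}$ in $T(\cO)$ is therefore $\{B_{m/2},A_{n/2-1}\}$ plus terms $\{B_i,A_j\}$ with $i>m/2$. These images form a basis of $\mathfrak e$.

(2) By Lemmas \ref{L:U} and \ref{L:pq}, each of the following families is linearly independent modulo $2$.
\begin{itemize}[leftmargin=*]
\item[(a)] A basis of the brackets among the $v^3_n$, a basis of the brackets among the $v^1_n$ and $v^2_n$, and the $\eta_{m,n}$.
\item[(b)] The brackets $\{v^i_m,\{v^j_n,\chi_0x\}\}$ with $(i,j)\ne(3,1),(3,2)$.
\item[(c)] The brackets $\{v^i_n,\chi_0x\}$.
\end{itemize}
By (c), there are no relations of length two in odd weight. In even weight, the free Lie algebra is $\Lambda^2V$ in length two and $V\otimes V\otimes\chi_0x$ in length three. So (a) leaves room for at most $2\Od^2-X^2\Od^2=\mathsf M-1$ relations. Likewise, (b) leaves room for at most $2X^2\Od^2=X^2(\mathsf M-1)+\mathsf S$.

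(3) Under the assumption, (a) and (b) are bases of the corresponding parts of both $\mathfrak a$ and $\bar\g$. Since they are independent modulo $2$, every integral element of these parts is a $\Z_{(2)}$-combination of them.

Let $\mathcal R\subset U(\mathfrak a)$ be the $\Z_{(2)}$-algebra generated by the $v^i_n$, the $\eta_{m,n}$, and $\chi_0x$. It is a lattice in each weight. In $\mathcal R/2\mathcal R$ we can use \eqref{eq:rewrite} to rewrite $v^3_mv^1_n$ and $v^3_mv^2_n$ as sums of products which start with some $v^1$ or $v^2$. We can also rewrite $\eta_{m,n}\cdot\chi_0x$ as $\chi_0x\cdot\eta_{m,n}$ plus words without any $\eta$. This process terminates, as one sees by ordering words first by the number of $\eta$'s and then lexicographically. So $\mathcal R/2\mathcal R$ is spanned by the words which avoid these pairs. The pairs do not overlap, so such words have generating series
\[
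\frac1{1-3\Od-X^2-X^2\Od^2+2\Od^2+X^4\Od^2}=\frac1{\mathsf D}.\qedhere
\]
\end{proof}

\subsection{Relations}
Let $I$ be the ideal of Lie relations among the generators in Proposition \ref{P:gens}. Let $I^{(r)}_k$ consist of the length $r$ parts of those relations of weight $k$ which have no shorter part. Identifying each generator with its leading term, we have $I^{(r)}_k\subset\bar I^{(r)}_k$.

\begin{prop}\label{P:rels}
For even $k$ and $r\in\{2,3\}$ we have $I^{(r)}_k=\bar I^{(r)}_k$. Equality holds throughout Proposition \ref{P:lead}\,{\rm(2)}.
\end{prop}
\begin{proof}
By \eqref{eq:alt}, the element $v^1_0+v^2_0+v^3_0$ commutes with $V_1$. Since $\g_1=E_{V_1}$, this gives the two relations needed for $k=2$. For $k\ge4$ we have $\dim M_k=\dim S_k+3$. By induction and Proposition \ref{P:lead}\,(2), it is enough to prove that
\begin{equation}\label{eq:count}
\dim I^{(2)}_k+\dim I^{(3)}_k\ge3+\dim I^{(2)}_{k-2}+2\dim S_k .
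\end{equation}
The first two terms on the right are supplied by the relations $[\xi_a,\sigma_{k-1,a}]$ of Lemma \ref{L:wall} and by $[\delta,I_{k-2}]$. So let $k\ge6$.

For odd $l$ and an operator $g$, let $\ell_l(g)$ be $-(l-1)!$ times the coefficient of $t_{l,(1,0)}$ in $g1$. This restricts to a character of $\g$. Let $j$ run over the odd integers with $3\le j\le k-3$. Given numbers $\alpha_j,\beta_j$, define a linear form $\omega$ on associative words in the generators by
\[
\omega(v\,\sigma_{j,\bar o}):=\alpha_j\ell_{k-j}(v),\qquad\omega(v\,\delta\,\sigma_{j,\bar o}):=\beta_j\ell_{k-2-j}(v)
\]
for generators $v$, and by zero on all other words. These forms kill the relations just listed. They also kill every product of a relation and a generator, because no relation has a term $[v,\delta]$. So \eqref{eq:count} follows once we show that $\omega$ descends to $U(\g)$ only if all $\alpha_j$ and $\beta_j$ vanish.

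Suppose that $\omega$ descends. Apply Lemma \ref{L:Farey}\,(2) to the four quadrants, using the forms $\omega(\Psi(o,\lambda)\,\cdot\,)$, and add. Since $\Psi(o,o)=1$, we obtain
\begin{equation}\label{eq:circle}
\sum_{\bar\nu=\bar o}\Big(c\,\nu^{-k}+\sum_j\nu^{-j}\big(\alpha_j\ell_{k-j}+\beta_j\ell'_{k-2-j}\big)\big(\Psi(o,\nu)\big)\Big)=0
\end{equation}
for a constant $c$, the sum being over primitive vectors. Here $\ell'_l(v\delta):=\ell_l(v)$, and $\ell'_l$ vanishes on all other words. If $\beta_j\ne0$, then $\ell'_{k-2-j}$ descends to $U(\g)$ because $\omega$ does.

Fix $l$ and put $G_\nu:=\ell_l(\mathbf G_\nu)$. We claim that
\begin{equation}\label{eq:entries}
\ell_l(\Psi(\lambda,\mu))=G_\lambda-G_\mu,\qquad\ell'_l(\Psi(\lambda,\mu))=\Big(\frac1l\frac d{d\tau}+\theta_\mu\Big)(G_\lambda-G_\mu).
\end{equation}
The first formula is clear. By Proposition \ref{P:gens}, both sides of the second satisfy
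\[
f(\lambda,\nu)=f(\lambda,\mu)+f(\mu,\nu)+(G_\lambda-G_\mu)(\theta_\nu-\theta_\mu),
\]
so their difference is additive. Consider a basis with shorter vector $\nu$ and ratio $w$. By \eqref{eq:asym} and Cauchy's estimate, both sides are $O(|\nu|^{-l-2}|w|^{\varepsilon-1})$. For the right-hand side we use $(\frac d{d\tau}+l\theta_\nu)(\nu^{-l}F(w))=\pm\nu^{-l-2}F'(w)$. Subdividing as in the proof of Lemma \ref{L:Farey} shows that the difference vanishes. This proves \eqref{eq:entries}.

By Lemma \ref{L:depthone}, on $\pm\HH$ the function $G_o(\tau)$ is $\pm g_l(\pm\tau)$ plus a constant. Moreover, $G_\nu=G_o|_l\gamma$ if $\gamma\in\Gamma(2)$ has bottom row $\nu$, and then $(\frac d{d\tau}+l\theta_\nu)G_\nu=G_o'|_{l+2}\gamma$. Insert \eqref{eq:entries} into \eqref{eq:circle}. The terms which come from $G_o$ cancel between $\nu$ and $-\nu$, since $j$ is odd. Put
\[
f_0:=\sum_j\alpha_jg_{k-j},\qquad f_1:=\sum_j\frac{\beta_j}{k-2-j}\,g'_{k-2-j}.
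\]
The upper half-plane then gives $\mathbb P(f_0+f_1+c_+)=0$ for some constant $c_+$. After substituting $\tau\mapsto-\tau$, the lower half-plane gives $\mathbb P(-f_0+f_1+c_-)=0$.

Take the sum and the difference of these identities, and apply Lemma \ref{L:Poincare} to $f_0$ and to $f_1$. Its growth assumption holds by Lemma \ref{L:Farey}\,(1) and Cauchy's estimate, because $j\ge3$. We conclude that $\alpha_j=\beta_j=0$ for all $j$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{T:structure}]
Taking the terms of lowest length in $I$, Proposition \ref{P:rels} gives $\dim\g_k\le\dim\mathfrak a_k$. Taking the terms of lowest depth gives $\dim\bar\g_k\le\dim(\g_k\cdot1)$. By Proposition \ref{P:lead} and the Poincar\'e--Birkhoff--Witt theorem,
\[
\frac1{\mathsf D}\le\Hi(U(\bar\g))\le\Hi(U(\g))\le\Hi(U(\mathfrak a))\le\frac1{\mathsf D}.
\]
So equality holds everywhere, and $\xi\mapsto\xi\cdot1$ is injective on $\g$. Moreover, $I$ is generated by lifts of the $I^{(2)}_k$ and $I^{(3)}_k$ with $k$ even. After removing $[\delta,I_{k-2}]$, there remain $\dim M_k+\dim S_k$ relations of weight $k$. They are independent modulo the consequences of relations of lower weight. Together with Proposition \ref{P:gens}, this proves (2).

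Proposition \ref{P:action} gives the grading, the action, which we write on the right, and the invariants. Let $\epsilon:\cZ\to\cZ_0=\C$ be the projection. It corresponds to evaluation at $1\in\mathcal W$. The map $\cZ\to U(\g)^\vee$ given by $f\mapsto(u\mapsto\epsilon(fu))$ is a morphism of graded algebras. It is surjective on indecomposables, because $\xi\mapsto\xi\cdot1$ is injective. So it is surjective.

Since $U(\g)^\vee$ is a polynomial ring, this map has a section, with image $\cZ'$ say. The multiplication map $M\otimes\cZ'\to\cZ$ is injective. Indeed, suppose that $\sum\phi_if_i=0$, with $\phi_i\in M$ nonzero and $f_i\in\cZ'$ homogeneous and linearly independent. Applying an element of $U(\g)$ dual to an $f_i$ of maximal weight gives $\phi_i=0$, a contradiction.

Finally, choose a graded linear projection $\pi:\cZ\to M$. Every nonzero $\g$-submodule of $\cZ$ contains a nonzero invariant. So $f\mapsto(u\mapsto\pi(fu))$ embeds $\cZ$ into $M\otimes U(\g)^\vee$. Comparing dimensions gives $\cZ=M\otimes\cZ'$, which proves (1).
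\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dim}]
By Theorem \ref{T:structure} and its proof, $\Hi(\cZ)=\mathsf M/\mathsf D$. By \eqref{eq:D}, this is $\Hi_{\Gamma(2)}$, and $(1-X^2)^2\mathsf D=1-3X-X^2+3X^3+2X^4$.
\end{proof}

\section{Variations and open questions}\label{S:open}

\subsection{Level one}
Conjecture \ref{C:BK} does not follow from our results. The lower bound in Subsection \ref{S:two} depends on the three nontrivial characters of $\mathsf C$. In level one, the leading terms of the generators of odd weight are the monomials $x^{2n}$. That these satisfy only the period polynomial relations is the content of Brown's totally odd version of the Broadhurst--Kreimer conjecture \cite{Br}. It would be interesting to characterize $\cZ_q$ inside $\cZ$ in terms of the action of $\g$.

\subsection{Other levels}
Deligne's theorem also covers the levels $3$, $4$, and $8$, and MacMahon considered congruence conditions modulo $5$. For $N\ge3$, the group $\Gamma(N)$ has modular forms of odd weight, so the formula must be modified. For which $N$ does an analogue of Theorem \ref{T:structure} hold?

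\subsection{Bases and identities}
Theorem \ref{T:dim} counts the linear relations among the series \eqref{eq:series}, but it does not list them. Is there a basis of $\cZ$ which consists of such series and has a simple combinatorial description? Can all the relations be explained by bijections between partitions?

\end{document}
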